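\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varpi}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\kk}{\langle k\rangle}
\newcommand{\yy}{\langle y\rangle}
\newcommand{\co}[1]{[\![#1]\!]}
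\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On the Three-Dimensional Steady Prandtl Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 3D steady Prandtl equations with the no-slip condition are locally well-posed for forward-moving data of Gevrey class $2$ in the spanwise variable. The secondary flow and the pressure gradient are arbitrary, and no monotonicity, symmetry or smallness is assumed. The proof rests on a quotient estimate for the linearized equations, in which the index $2$ is sharp.
\end{abstract}
\maketitle

\section{Introduction}
We study the steady Prandtl equations in three space dimensions,
\begin{equation}\label{P}
\left\{
\begin{aligned}
&U\cdot\nabla U+vU_y-U_{yy}+\nabla p=0,\\
&\dv U+v_y=0,\\
&U|_{y=0}=0,\quad v|_{y=0}=0,\quad U|_{y\to\infty}=U_e,\quad U|_{x=0}=U_0,
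\end{aligned}
\right.
\end{equation}
in $\Omega=\{0<x<L,\ y>0,\ z\in\T\}$. Here $U=(u,w)$ is the tangential velocity, $v$ is the normal velocity, and $\nabla$ and $\dv$ act in $(x,z)$. The outer flow $U_e=(u_e,w_e)(x,z)$ and the pressure $p(x,z)$ are given and obey Bernoulli's law $U_e\cdot\nabla U_e+\nabla p=0$. When $u>0$, the variable $x$ acts as a time, and the problem is to continue the profile $U_0=(u_0,w_0)$ downstream.

Let us recall what is known. In two dimensions Oleinik solved this problem by the von Mises transformation, for compatible profiles with $u_0>0$ and positive wall shear \cite{OS}. Guo and Iyer \cite{GI1} proved higher regularity, and Dalibard and Masmoudi \cite{DM} showed that the solution may end at a separation point. The corresponding expansions of Navier--Stokes flows were justified by Guo and Iyer \cite{GI2}, Gao and Zhang \cite{GZ}, and Iyer and Masmoudi \cite{IM}.

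In three dimensions the direction of $U$ varies across the layer. This is the secondary flow, and it causes a loss of one tangential derivative which the von Mises variables do not remove. Well-posedness in three dimensions is the third open problem in the book of Oleinik and Samokhin \cite{OS}; see also \cite{SWY}. For the unsteady system the picture is clear. G\'erard-Varet and Dormy \cite{GD} found modes growing like $e^{c\sqrt kt}$, and Liu, Wang and Yang \cite{LWY} showed that secondary flow produces such modes. Well-posedness in Gevrey class $2$ was proved by Dietert and G\'erard-Varet \cite{DG} in two dimensions and by Li, Masmoudi and Yang \cite{LMY} in three.

For the steady system \eqref{P}, the results we know of stay close to two dimensions. Shen, Wang and Yang \cite{SWY} treat small perturbations of a planar monotone layer under a constant outer flow. Guo, Li, Ma and Zhang \cite{GLMZ} treat axisymmetric layers with swirl, which do not depend on the second tangential variable. We know of no existence theorem for general data, even analytic ones.

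Our first result gives such a theorem. Write $f_k$ for the Fourier coefficients of $f$ in $z$. Let $\cG_\rho$ and $\cD_\rho$ be the Fr\'echet spaces of smooth functions for which, respectively,
\[
\sup_{x,y,k}e^{\rho'|k|^{1/2}}|\p_x^j\p_y^if_k|<\infty,\qquad
\sup_{x,y,k}e^{\rho'(|k|^{1/2}+y^2)}|\p_x^j\p_y^if_k|<\infty
\]
for all $i,j\ge0$ and $\rho'<\rho$. Put $\cG=\bigcup_{\rho>0}\cG_\rho$ and $\cD=\bigcup_{\rho>0}\cD_\rho$. We assume that $U_e$ is defined on $[0,1]\times\T$ and that
\begin{equation}\label{H}
\begin{aligned}
&U_e\in\cG,\qquad u_e>0,\qquad U_0-U_e|_{x=0}\in\cD,\\
&U_0|_{y=0}=0,\qquad \p_yu_0|_{y=0}>0,\qquad u_0>0\ \text{ for }y>0.
\end{aligned}
\end{equation}
We call $U_0$ \emph{compatible} if \eqref{P} has a formal solution $\sum_{j\ge0}x^jU_j(y,z)$ with $U_j$ smooth up to $y=0$. These are the usual corner conditions. They restrict only the Taylor series of $U_0$ at the wall, and leave the wall shear free (Remark \ref{rem}).

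\begin{theorem}\label{main1}
Assume \eqref{H} and let $U_0$ be compatible. Then there is $L>0$ such that \eqref{P} has exactly one solution on $0\le x\le L$ with $U-U_e\in\cD$. It satisfies $u\ge c\min(y,1)$ for some $c>0$.

If $U_0^n$ are compatible and $U^n_0-U_0\to0$ in some $\cD_\rho$, then for large $n$ the solutions $U^n$ exist on a common interval, and on it $U^n-U\to0$ in some $\cD_{\rho'}$.
\end{theorem}

Our second result concerns the index $2$. Set
\[
v[A]=-\int_0^y\dv A\,dy',\qquad v=v[U],\qquad P=U\cdot\nabla+v\p_y-\p_y^2 .
\]
The linearization of \eqref{P} at $U$ is
\begin{equation}\label{L}
\cL_UA=PA+A\cdot\nabla U+v[A]U_y .
\end{equation}
We invert $\cL_U$ in Gevrey class $2$ for every profile with the regularity and positivity in \eqref{H} and with $U_{yyy}|_{y=0}=0$. This is not possible in any larger Gevrey class.

\begin{theorem}\label{main2}
There are $L_1>0$ and a profile $U=U(y)$ satisfying \eqref{H} and $U_{yyy}(0)=0$ with the following property. For $s>2$, $\rho>0$, $N\ge0$ and $0<L\le L_1$, there is no constant $C$ such that
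\begin{equation}\label{false}
\|A\|_{L^2(\Omega)}\le C\sum_{i+j\le N}\big\|e^{\rho|\p_z|^{1/s}}\p_x^j\p_y^i\cL_UA\big\|_{L^2(\Omega)}
\end{equation}
for all smooth $A$ supported in $\{x\ge0,\ 3\le y\le12\}$.
\end{theorem}

The sign conditions in Theorem \ref{main1} are those of Oleinik's planar theorem, and nothing of this kind is asked of $w_0$ or $p$. The theorem does not contain the result of \cite{SWY}, which needs only finitely many derivatives and holds on long intervals. Theorem \ref{main2} is a linear statement about a frozen profile, which is not itself a solution of \eqref{P}; we do not claim nonlinear ill-posedness. Its mechanism is that of \cite{GD}. Explicit modes of the type we use were studied by De Anna and Kortum \cite{DK1}; see also \cite{DK2}.

To prove Theorem \ref{main1}, we build an approximate solution and find the remainder by Newton's method. The main task is to estimate solutions of $\cL_UA=f$. As in \cite{DG,LMY}, we write $A=\eta U_y+V$ and choose $\eta$ to cancel the term $v[A]U_y$. In those works $\eta$ vanishes at the wall. A derivative is then lost through the term $2U_{yy}\cdot\nabla\eta_y$, whose coefficient equals $2\nabla p$ at the wall. In the steady problem the evolution term $u\p_x$ degenerates there, and a formal count gives only the Gevrey index $4/3$.

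We use instead the quotient method of Gao and Zhang \cite{GZ}, which develops an idea of Guo and Iyer \cite{GI2}: one divides by a function that vanishes at the wall like $u$, and estimates the quotient. We take $\eta$ to be such a quotient. The dangerous coefficient then becomes $2(U_y-2U/y)_y$, which is $O(y^2)$. The price is that $\eta$ has a nonzero wall value. This value is transported along the wall shear and is forced by the trace of a second quotient. The energy identity of \cite{GZ} contains a positive boundary term, of which only the sign is needed there. It controls exactly this trace, and so closes the estimate.

Section 2 constructs the approximate solution, Section 3 contains the linear estimates, and Section 4 proves the theorems. A solvability lemma is proved in the Appendix.

\section{Construction of an approximate solution}
Fix a smooth nondecreasing function $\vp(y)$, equal to $y$ for $y\le\frac12$ and to $1$ for $y\ge2$. Fix a cut-off $\chi$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Subscripts $1,2$ on a vector denote its $x$ and $z$ components. We shall use the classical fact that $1/f\in\cG$ if $f\in\cG$ has a positive lower bound.

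The first lemma is the quotient formula used in \cite{GI1,GZ}.

\begin{lemma}\label{quot}
Let $u$ be comparable to $\vp$, and put $\cV F=U_y\int_0^yF_1u^{-1}dy'$. If $G/u$ is locally $H^1$ in $y$ and vanishes at $y=0$, then the problem
\[
uA-U_y\int_0^yA_1\,dy'=G,\qquad A|_{y=0}=0
\]
has the unique solution $A=(I+\cV)(G/u)$.
\end{lemma}
\begin{proof}
With $\Phi=\int_0^yA_1$, the first component reads $u^2(\Phi/u)_y=G_1$, and $\Phi/u$ vanishes at the wall. Also $A=G/u+U_y\Phi/u$.
\end{proof}

Equation \eqref{P} can be written as
\[
uU_x-U_y\int_0^yu_x\,dy'=U_{yy}-\nabla p-wU_z+U_y\int_0^yw_z\,dy' .
\]
By Lemma \ref{quot}, each coefficient of the formal solution is determined by the preceding ones. The recursion involves only products, derivatives, integrals in $y$, division by $\vp$, and the fixed function $\vp/u_0\in\cG$. Hence all the functions $U_j-\p_x^jU_e|_{x=0}/j!$ lie in one space $\cD_\rho$, and they depend continuously on $U_0$.

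\begin{remark}\label{rem}
Let $\tau(x,z)\in\cG$ be any vector field with $\tau_1>0$. Inserting $\tau y+\sum_{i\ge2}\tau^{(i)}y^i$ into \eqref{P} determines the $\tau^{(i)}$ one after another. Suppose that $U_0$ satisfies \eqref{H} and has this series, taken at $x=0$, as its Taylor series at the wall. By induction, each right-hand side $G$ in the recursion has the same Taylor series in $y$ as its formal counterpart, which is $O(y^2)$. So $U_0$ is compatible.
\end{remark}

\begin{proposition}\label{app}
Under the assumptions of Theorem \ref{main1} there are $\rho_0,L_0\in(0,1]$ and $U^s=(u^s,w^s)$, defined for $0\le x\le L_0$, such that $U^s|_{x=0}=U_0$, $u^s$ is comparable to $\vp$, and
\begin{equation}\label{Us}
U^s-U_e\in\cD_{4\rho_0},\qquad U_e,\ \vp/u^s\in\cG_{4\rho_0},\qquad U^s=U^s_{yyy}=0\ \text{ on }y=0 .
\end{equation}
The error $R^s=U^s\cdot\nabla U^s+v[U^s]U^s_y-U^s_{yy}+\nabla p$ belongs to $\cD_{4\rho_0}$, vanishes to infinite order at $x=0$, and is $O(y^2)$ at the wall.
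\end{proposition}
\begin{proof}
Borel's lemma in the Fr\'echet space $\cD_\rho$ gives $\bar U\in U_e+\cD_\rho$ with Taylor series $\sum x^jU_j$. Put
\[
U^s=\bar U-\chi(y)\Big(\bar U|_{y=0}+\frac{y^2}2(\bar U_{yy}|_{y=0}-\nabla p)+\frac{y^3}6\bar U_{yyy}|_{y=0}\Big).
\]
For a field vanishing at the wall, the error and its $y$-derivative at $y=0$ are $\nabla p-U_{yy}$ and $-U_{yyy}$. So the correction vanishes to infinite order at $x=0$, and $R^s=O(y^2)$. The decay of $R^s$ follows from Bernoulli's law. It remains to take $L_0$, and then $\rho_0$, small.
\end{proof}

\section{Estimates for the remainder}
Let $Q(A,B)=A\cdot\nabla B+v[A]B_y$. Then $U=U^s+Z$ solves the equations in \eqref{P} if
\begin{equation}\label{rem-eq}
\cL_{U^s}Z+Q(Z,Z)=-R^s .
\end{equation}
In this section we use only \eqref{Us} and the positivity of $u^s$. All unknowns are defined for $x<L$ and vanish for $x<0$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\Omega)$, $|\cdot|_0$ for the $L^2_{x,z}$ norm on the wall, and $\yy=1+y$.

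\subsection{Weights and the main estimate}
Let $K$ be a large constant, $0\le\sigma\le K^{-1/2}$ and $0<M<\infty$. We use the following symbols, which act as Fourier multipliers in $z$:
\begin{gather*}
\kk=K+|k|,\qquad \phi=\kk^{1/2}+\sigma\min(\kk,M),\qquad \vt=\phi/\kk,\\
\la=\phi+\vp y^2,\qquad\La=\la+\kk,\qquad \Gamma=1+\vp^3\la,\qquad\mu=\la^{1/6}\Gamma^{1/3}.
\end{gather*}
The parameters $\sigma$ and $M$ serve only to propagate analyticity in the Appendix; in Proposition \ref{key} and Section 4, $\sigma=0$. Constants in $\lesssim$ depend on $\rho_0$ and on finitely many bounds from \eqref{Us}, but not on $K,L,\sigma,M$. Constants in $\lesssim_K$ may also depend on $K$. We have
\begin{equation}\label{sym}
K\le\kk\le\phi^2,\qquad \phi^{-1}\le\vt\le2K^{-1/2},\qquad\vt\La\lesssim\la,\qquad\mu\sim\la^{1/6}+\vp\la^{1/2}.
\end{equation}
For $\rho_0/2<t\le\rho_0$ and $L\le\min(L_0,\rho_0/4K)$, set
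\[
E_t=e^{(t-Kx)\la}.
\]
A \emph{weight} is $E_t$ times a product of powers of $\kk,\phi,\la,\La,\Gamma$, with the moduli of the exponents adding up to at most $20$. For a weight $W$, direct differentiation shows that $\beta=W_y/W$ satisfies
\begin{equation}\label{beta}
W_x=-K\la W,\qquad \beta^2+|\beta_y|+|\beta|/\vp\lesssim\vp\la .
\end{equation}

Define
\begin{gather*}
\|f\|_{s,W}=\sum_{i+j+n\le s}\big(\|\La^nW\p_x^j\p_y^if\|+\|\La^nW\p_x^j\p_y^{i+1}f\|\big),\\
\|f\|_{\Y^s_W}=\|f/\vp\|_{s,W},\qquad
\|f\|_{\X^s_W}=\|f_x\|_{s,W}+\|f\|_{s,\La W}+\|f_{yy}\|_{\Y^s_W}.
\end{gather*}
In $\Y^s_W$ we require $f/\vp=0$ on the wall, and in $\X^s_W$ we require $f=f_{yy}/\vp=0$ there. Write $\X_t=\X^{12}_{E_t}$ and $\Y_t=\Y^{12}_{E_t}$. Let $\tn{\cdot}_t$ be the norm of $\X_t$ with $E_t$ replaced by $\La^{40}E_t$. Since $\La\lesssim\la^2$,
\begin{equation}\label{loss}
\tn A_{t'}\lesssim(t-t')^{-80}\|A\|_{\X_t}\qquad\text{for }t'<t .
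\end{equation}

We also have
\begin{equation}\label{Q}
\|Q(A,B)\|_{\Y_t}\lesssim\|A\|_{\X_t}\|B\|_{\X_t}.
\end{equation}
To see this, write $Q/\vp=(A/\vp)\cdot\nabla B+(v[A]/\vp)B_y$, which vanishes on the wall. Near the wall, $A/\vp$ and $v[A]/\vp$ are the averages of $A_y$ and $-\dv A$ over $(0,y)$, and averaging is bounded on Sobolev spaces. For large $y$, $v[A]$ is bounded, and we put the weights in $y$ on $B$. Now apply Leibniz's rule and the subadditivity of $\phi$ and $\kk$, and bound the factor with fewer derivatives in $\ell^1_kL^\infty_{x,y}$. Sobolev's inequality holds uniformly here, because the weights decrease in $x$ and increase in $y$.

Let $\Pi$ be the identity, or the projection $\Pi_n$ on the modes $|k|\le n$ with $n$ large. A \emph{background of radius $t$} is a field
\[
U=\Pi(U^s+Z),\qquad\tn Z_t\le\delta ,
\]
the norm being taken with $\sigma=0$. We allow $\sigma>0$ only if $\Pi=\Pi_n$. In that case $\Pi U^s$, $\vp/\Pi u^s$ and $\Pi Z$ are analytic in $z$, and we take $\sigma$ so small that the finitely many norms of these functions used below are at most doubled, for all $M$.

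The central estimate of the paper is the following.

\begin{proposition}\label{key}
There are $K$ and $\delta>0$, independent of $L$, with the following property. Let $\rho_0/2<t'<t\le\rho_0$, let $U$ be a background of radius $t$, and let $f\in\Y_t$. Then $\cL_UA=f$ has a unique solution in $\X_{t'}$, and
\begin{equation}\label{key-est}
\|A\|_{\X_{t'}}\lesssim_K(t-t')^{-53}\|f\|_{\Y_t}.
\end{equation}
\end{proposition}

For a coefficient $q(x,y,z)$ put
\[
\co q=\sum_m\sup_{x,y}\,(1+|m|)^{25}e^{(t-Kx)(|m|^{1/2}+\sigma|m|)}|q_m(x,y)| .
\]
This is an algebra norm. For $r=r(x,y)>0$ we write $q=\cO(r)$ if $\co{q/r}\lesssim1$. Set
\[
a=\vp/u,\qquad d=\yy^{-3}e^{-(t-Kx)\vp y^2}.
\]
Let $\p^i$ stand for any derivative of order $i\le8$ in $(x,y,z)$. For small $\delta$, Sobolev's inequality and a Neumann series for $a$ show that every background satisfies
\begin{equation}\label{bg}
a\gtrsim1,\qquad\p^ia,\ \p^iU=\cO(1),\qquad\p^iU_y=\cO(\yy^{-2}d),\qquad U=U_{yyy}=0\ \text{ on }y=0 .
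\end{equation}
In particular $U,\nabla U,\nabla^2U=\cO(\vp)$ and $v,\nabla v=\cO(\vp^2\yy)$.

\begin{lemma}\label{mult}
Let $W$ be a weight and $\cE=WqW^{-1}-q$. For fixed $(x,y)$ we have, in $L^2(\T)$,
\[
\|W(qf)\|\lesssim\co q\|Wf\|,\qquad\|\la^{-r}\cE h\|\lesssim\co q\|\vt\la^{-r}h\|\quad(r=0,\tfrac12).
\]
\end{lemma}
\begin{proof}
Let $m=k-l$. Each of $\kk,\phi,\la,\La,\Gamma$ is a positive, nondecreasing, concave function of $\kk\in(0,\infty)$. So the ratio of its values at $k$ and $l$ is at most $1+|m|$, and the logarithm of this ratio has modulus at most $(1+|m|)^2/\langle l\rangle$. Moreover $|\phi(k)-\phi(l)|\le\min(|m|\vt(l),|m|^{1/2}+\sigma|m|)$. Therefore
\[
\Big|\frac{W(k)}{W(l)}-1\Big|\lesssim\vt(l)(1+|m|)^{22}e^{(t-Kx)(|m|^{1/2}+\sigma|m|)},
\]
and Young's inequality gives both bounds.
\end{proof}

\subsection{The quotient estimates}
We need the Hardy-type inequality of \cite{GI2} and \cite[Lemma 3.1]{GZ}:
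\[
\|h\|^2_{L^2_y}\lesssim\xi\|\sqrt\vp h_y\|_{L^2_y}^2+\xi^{-2}\|\vp h\|_{L^2_y}^2,\qquad0<\xi\le1 .
\]
It follows from $\|H\|_{L^2_y}\le2\|yH_y\|_{L^2_y}$ with $H=\chi(y/\xi)h$. Taking $\xi=(K\phi)^{-1/3}$ in each Fourier mode, we obtain
\begin{equation}\label{hardy}
K^{1/3}\|\mu h\|^2\lesssim K\|\vp\la^{1/2}h\|^2+\|\sqrt\vp h_y\|^2 .
\end{equation}

Put $g=\vp'/\vp$, $\gamma=2g$ and $\kappa=\gamma^2-\gamma'$. Thus $\gamma=2/y$ and $\kappa=6/y^2$ near the wall. Define
\[
P_0=P,\qquad P_1=P-\gamma\p_y,\qquad P_2=P+\kappa .
\]
Up to a term of order zero, $P_1$ is $\vp^{-1}P\vp$, the operator that governs quotients. Let
\[
N_W(f)=\|\mu Wf\|+\|\sqrt\vp Wf_y\|+\|\vt\la^{-1/2}\vp Wf_x\| .
\]

\begin{lemma}\label{scalar}
Assume \eqref{bg}, let $K$ be large, and let $W$ be a weight. Suppose $\La^nW\p_x^j\p_y^if\in L^2$ for $i+j\le4$ and all $n$.
\begin{itemize}
\item[(i)] Without any condition on the wall,
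\[
N_W(f)\lesssim\big\|(\vp/\mu+\vt\la^{-1/2})WP_0f\big\|+|Wf|_0+|\kk^{-1}Wf_x|_0 .
\]
This remains true if a term $\cO(\vp)f$ is added to $P_0f$.
\item[(ii)] If $f_y=0$ on the wall, then
\[
N_W(f)+|Wf|_0\lesssim K^{-1/6}\|\la^{-1/2}WP_1f\| .
\]
\item[(iii)] If $f=f_y=0$ on the wall, then
\[
N_W(f)+\big\|\vt\la^{-1/2}W(f_y/\vp,\ f/\vp^2)\big\|\lesssim K^{-1/6}\|\la^{-1/2}WP_2f\| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Write $P_j=U\cdot\nabla+v\p_y-\ell_j$ and $F=P_jf$. With $\theta=w/u=\cO(1)$,
\begin{equation}\label{norm}
\vp f_x+\vp\theta f_z+avf_y-a\ell_jf=aF .
\end{equation}
Let $h=Wf$, so that $Wf_x=h_x+K\la h$ and $Wf_y=h_y-\beta h$.

\emph{Step 1: second derivatives.} If $j=0$, assume for the moment that $f=0$ on the wall. Take $(r,\alpha)=(1,1),(0,2),(3,3)$ for $j=0,1,2$, and put
\[
n=\vp^r(h/\vp^r)_y=h_y-rgh .
\]
Then $n=0$ on the wall, and $\ell_jh=n_y+\alpha gn$ outside $\frac12\le y\le2$. Let $B=\|(\vp\la)^{1/2}n\|+\|\vp\La h\|$. By \eqref{beta},
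\[
\|W\ell_jf-n_y-\alpha gn\|+\|\vp Wf_z\|+\|\vp^2\yy Wf_y\|\lesssim B .
\]
So Lemma \ref{mult} turns \eqref{norm} into
\[
\vp(h_x+K\la h)-a(n_y+\alpha gn)=G,\qquad\|G\|\lesssim\|WF\|+B+K^{-1/2}(\|n_y\|+\|gn\|).
\]
We test this with $\tilde n=-n_y-(r+1)gn$. Integration by parts gives $\langle\vp H,\tilde n\rangle=\langle\vp(H_y-rgH),n\rangle$ for any $H$. Since $\la_y^2\lesssim\vp\la$, the first term satisfies
\[
\langle\vp(h_x+K\la h),\tilde n\rangle=\langle\vp(n_x+K\la n+K\la_yh),n\rangle\ge\tfrac K2\|(\vp\la)^{1/2}n\|^2-CK\|\vp h\|^2 .
\]
The second term is
\[
\int an_y^2+\Big(\alpha(r+1)ag^2-\frac{\alpha+r+1}2(ag)_y\Big)n^2\ge c\big(\|n_y\|^2+\|n/\vp\|^2\big)-C\|\sqrt\vp n\|^2,
\]
because $-(ag)_y=a/y^2+O(1/y)$ near the wall. For large $K$ it follows that
\[
\|n_y\|+\|n/\vp\|+B\lesssim\|WF\|+\|\vp\La Wf\| .
\]
The right side therefore bounds $\|W\ell_jf\|$ and, by \eqref{norm}, $\|\vp Wf_x\|$. If $j=2$, the identity $\langle n/\vp,h/\vp^2\rangle=-\frac32\int\vp'\vp^{-4}h^2$ shows that it also bounds $\|Wf/\vp^2\|$, and hence $\|Wf_y/\vp\|$.

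We apply this with the weight $W'=\vt\la^{-1/2}W$. If $j=0$, we first subtract $l=\chi(\phi^{1/3}y)f|_{y=0}$ from $f$. Each mode of $l$ is supported in $y\le\phi^{-1/3}$, where all our symbols are comparable to their wall values. Hence
\[
\|W'(P_0l,\ l_{yy},\ \vp l_x,\ \vp\La l)\|\lesssim[f]:=|Wf|_0+|\kk^{-1}Wf_x|_0 .
\]
Put $[f]=0$ for $j=1,2$. Let $S=\|W'(\ell_jf,\vp f_x)\|$, with $\|W'(f_y/\vp,f/\vp^2)\|$ added if $j=2$. Since $\vt\La\lesssim\la$, we have shown that
\begin{equation}\label{S}
S\lesssim\|\vt\la^{-1/2}WF\|+\|\vp\la^{1/2}h\|+[f].
\end{equation}

\emph{Step 2: the quotient identity.} Let $J^2$ be the right side of \eqref{hardy}. Note that $\|\sqrt\vp Wf_y\|\lesssim J$ by \eqref{beta}. We apply $W$ to \eqref{norm} and test with $\vp h$. The first term is at least $K\|\vp\la^{1/2}h\|^2$. Integration by parts gives
\begin{align*}
-\langle ah_{yy},\vp h\rangle&=\|\sqrt{a\vp}\,h_y\|^2-\tfrac12|\sqrt a\,h|_0^2+O(\|h\|^2),\\
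-\langle a\gamma h_y,\vp h\rangle&=|\sqrt a\,h|_0^2+O(\|h\|^2),
\end{align*}
and $\langle a\kappa h,\vp h\rangle\ge-C\|h\|^2$. Thus the boundary term in $-\langle a\ell_jh,\vp h\rangle$ is $-\frac12|\sqrt ah|_0^2$ for $j=0$, is $+\frac12|\sqrt ah|_0^2$ for $j=1$, and vanishes for $j=2$.

For the other terms we use Lemma \ref{mult}, \eqref{beta} and $\vt|k|\le\la$, and we integrate by parts in $z$ in the first line:
\begin{align*}
|\langle\vp W(\theta f_z),\vp h\rangle|&\lesssim\|\vp\la^{1/2}h\|^2,\\
|\langle W(avf_y),\vp h\rangle|+|\langle a(W\ell_jf-\ell_jh),\vp h\rangle|&\lesssim J\|\vp\la^{1/2}h\|,\\
|\langle W(a\ell_jf)-aW\ell_jf,\vp h\rangle|&\lesssim S\|\vp\la^{1/2}h\|,\\
|\langle W(aF),\vp h\rangle|&\lesssim\|(\vp/\mu)WF\|\,\|\mu h\| .
\end{align*}
Here $\|\vp\la^{1/2}h\|\le K^{-1/2}J$, and $\|h\|\le\|\mu h\|\lesssim K^{-1/6}J$ by \eqref{hardy}. Inserting \eqref{S} and taking $K$ large, we get
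\[
J\lesssim K^{-1/6}\big\|(\vp/\mu+\vt\la^{-1/2})WF\big\|+[f].
\]
For $j=1$ the same bound holds for $|h|_0$. Together with \eqref{S}, \eqref{sym} and $\vp/\mu\lesssim\la^{-1/2}$, this gives the three estimates. A term $\cO(\vp)f$ in (i) is absorbed because $\vp\la^{-1/2}\lesssim K^{-1/2}\mu$.
\end{proof}

\begin{lemma}\label{transport}
Assume \eqref{bg} and let $K$ be large. Let $\tau$ be $U_y|_{y=0}$ or $U|_{y=\infty}$, and let $|E_tF|_0<\infty$. Then $\dv(\eta\tau)=F$ has a unique solution $\eta(x,z)$ vanishing for $x<0$, and
\[
|\phi E_t\eta|_0+|\vt E_t\eta_x|_0\lesssim|E_tF|_0 .
\]
\end{lemma}
\begin{proof}
Divide by $\tau_1$, whose reciprocal is a boundary value of $a$. Apply $\phi^{1/2}E_t$ at $y=0$ and test with $\phi^{1/2}E_t\eta$. By Lemma \ref{mult},
\[
K|\phi E_t\eta|_0^2\lesssim|\phi E_t\eta|^2_0+|E_tF|_0|\phi E_t\eta|_0 .
\]
The equation then bounds $\eta_x$. The same estimate holds for the Fourier truncations of the equation, which gives existence. Uniqueness follows from the $L^2$ energy estimate.
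\end{proof}

\subsection{The linearized system}
Besides $\cL_U$ we use the scalar operator
\[
\cS_U\zeta=P\zeta-(v_y+gv-\vp''/\vp)\zeta,\qquad\text{for which}\qquad\cS_U(\vp\eta)=\vp(P_1\eta-v_y\eta).
\]
The next lemma reduces solvability to an a priori bound in $L^2$. It is proved in the Appendix.

\begin{lemma}\label{solve}
Let $\cT$ be $\cL$ or $\cS$. Take $K$ large and then $\delta$ small. Suppose that
\begin{equation}\label{low}
\|\Gamma^{-1}E_{t'}A\|\lesssim\|\cT_UA\|_{\Y_{t'}}
\end{equation}
for all $t'<t$, all backgrounds $U$ of radius $t$, all allowed $\sigma,M$ and all $A\in\X_t$. Then Proposition \ref{key} holds with $\cT$ in place of $\cL$.
\end{lemma}

Since $\cS_U=P+\cO(\vp)$, Lemma \ref{scalar}(i) gives \eqref{low} for $\cS$. So Proposition \ref{key} holds for $\cS$, and we may use it below.

\medskip
\noindent{\bf Proof of Proposition \ref{key}.}
By Lemma \ref{solve}, it suffices to prove \eqref{low} for $\cL$. Let $A\in\X_t$ and $f=\cL_UA$.

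\emph{Step 1: the quotient $\eta$.} We solve
\begin{equation}\label{eta}
P_1\eta-v_y\eta=-v[A].
\end{equation}
Let $U_\infty=U|_{y=\infty}$, and use Lemma \ref{transport} to solve $\dv(\eta_\infty U_\infty)=-v[A]|_{y=\infty}$. By this equation, $\eta_\infty$ has $13$ derivatives in $x$ at every radius $t''<t$. The function
\[
H=v[A]+(P_1-v_y)\big((1-\chi(y))\eta_\infty\big)
\]
vanishes on the wall, and equals $\int_y^\infty\dv A\,dy'+\dv(\eta_\infty(U-U_\infty))$ for $y\ge2$. So $\vp H\in\Y_{t''}$, and $\cS_U\zeta=-\vp H$ has a solution which lies in $\X_{t''}$ for all $t''<t$. These spaces do not depend on $\sigma$, since $M$ is finite. Then $\eta=\zeta/\vp+(1-\chi(y))\eta_\infty$ solves \eqref{eta}. Define
\[
V=A-\eta U_y,\qquad b=\eta_y,\qquad c=P_2b,\qquad\eta_0=\eta|_{y=0},\qquad\eta_1=\eta-\eta_0=\int_0^yb\,dy' .
\]

\emph{Step 2: the equations.} Put $R=\p_y(PU)=PU_y+U_y\cdot\nabla U+v_yU_y$. It vanishes on the wall by \eqref{bg}, so $R$ and $\nabla R$ are $\cO(\vp d)$. From \eqref{L}, \eqref{eta} and $P(\eta U_y)=U_yP\eta+\eta PU_y-2bU_{yy}$ we get
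\begin{equation}\label{V}
PV+V\cdot\nabla U=f-\eta R+b(2U_{yy}-\gamma U_y).
\end{equation}
Next we differentiate \eqref{eta} in $y$ and use $\dv A=\dv V+U_y\cdot\nabla\eta-v_{yy}\eta$. The terms with $\eta$ cancel, leaving $Pb-(\gamma b)_y=\dv V$. Equivalently,
\begin{equation}\label{c}
c=\dv V+\gamma b_y+\gamma^2b .
\end{equation}

We expand \eqref{eta} at the wall, where $U,v_y=O(y)$ and $v,v[A]=O(y^2)$. The order $y^{-1}$ gives $b=0$, and the order $y^0$ gives $3b_y=0$. Thus $b=b_2y^2+b_3y^3+O(y^4)$, and
\[
c=-b_{yy}+6b/y^2+O(y^3)=4b_2+O(y^2),\qquad\gamma b_y+\gamma^2b=8b_2+O(y).
\]
With $\tau=U_y|_{y=0}$, we conclude from \eqref{c} that
\begin{equation}\label{wall}
b=b_y=c_y=0,\qquad V=-\eta_0\tau,\qquad\dv(\eta_0\tau)=c\qquad\text{on }y=0 .
\end{equation}

We now compute $P_1c$. The divergence of \eqref{V} is, with $i,j$ summed over $x,z$,
\[
P\dv V=\dv\big(f-\eta R+b(2U_{yy}-\gamma U_y)\big)-2\p_iU_j\,\p_jV_i-\nabla v\cdot V_y-V\cdot\nabla\dv U .
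\]
From $Pb=c-\kappa b$ we have
\[
Pb_y=(c-\kappa b)_y-U_y\cdot\nabla b-v_yb_y,\qquad b_{yy}=U\cdot\nabla b+vb_y-c+\kappa b,
\]
and therefore
\[
P(\gamma b_y+\gamma^2b)=\gamma c_y-(\gamma U_y+2\gamma'U)\cdot\nabla b-(\gamma v)_yb_y+v(\gamma^2)'b+r_1c-r_2b_y-r_3b,
\]
where
\[
r_1=2\gamma'+\gamma^2,\qquad r_2=\gamma\kappa+\gamma''+2(\gamma^2)',\qquad r_3=\gamma\kappa'+r_1\kappa+(\gamma^2)'' .
\]
All three vanish where $\gamma=2/y$, so they are supported in $[\frac12,2]$. Adding the two identities, we find that the coefficient of $\nabla b$ in $P_1c$ is
\[
2U_{yy}-2\gamma U_y-2\gamma'U=2(U_y-\gamma U)_y=\cO(\vp^2).
\]
Indeed, $U$ has no cubic term at the wall, so $U_y-2U/y=-\tau+O(y^3)$.

The term $\dv(\eta R)$ still contains $R_1\p_x\eta_1$, which we cannot estimate. To remove it, put
\[
q=R_1/u,\qquad\tilde c=c+q\eta_1 .
\]
By \eqref{bg}, $q$, $q_y$, $qv$ and $\vp P_1q$ are $\cO(d)$. We have
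\[
P_1(q\eta_1)=R_1\p_x\eta_1+q(w\p_z\eta_1+vb-b_y-\gamma b)-2q_yb+\eta_1P_1q .
\]
Since $\eta_1=O(y^3)$, \eqref{wall} also holds for $\tilde c$. Collecting terms,
\begin{equation}\label{ct}
\begin{aligned}
P_1\tilde c={}&\dv f+\cO(\vp)(\tilde c,V,\nabla V)+\cO(\vp^2\yy)V_y+\cO(\vp^2)\nabla b+\cO(1)(b_y,\ b/\vp)\\
&+\cO(\vp d)(\eta_0,\nabla\eta_0,\p_z\eta_1)+\cO(d/\vp)\eta_1 .
\end{aligned}
\end{equation}

\emph{Step 3: the estimates.} We work at radius $t'$, also in the definition of $d$, and take $W=\Gamma^{-1}E_{t'}$. The functions $V,b,\tilde c$ have the regularity required in Lemma \ref{scalar}. Define
\begin{align*}
X_c&=N_W(\tilde c)+|W\tilde c|_0,&
X_b&=N_{\la^{1/2}\mu W}(b)+\|\vt\mu W(b_y/\vp,\ b/\vp^2)\|,\\
X_V&=N_{\la W}(V),&
X_0&=|\phi W\eta_0|_0+|\vt W\p_x\eta_0|_0 .
\end{align*}

We start with $\eta$; this is where the factor $\Gamma^{-1}$ is needed. Note that $dW=\yy^{-3}\Gamma^{-1}e^{(t'-Kx)\phi}$, $\la\lesssim\phi\yy^2$ and $\la^{1/2}\mu^2=\la^{5/6}\Gamma^{2/3}$. Since $\Gamma^{-1/3}$ decreases in $y$, Hardy's inequality gives $\|y^{-1}\Gamma^{-1/3}\eta_1\|_{L^2_y}\le2\|\Gamma^{-1/3}b\|_{L^2_y}$ in each mode. Hence
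\begin{equation}\label{e1}
\|\vp^{-1}\la^{1/2}\mu^2\,dW\eta_1\|\lesssim\|\la^{1/2}\mu^2Wb\|\le X_b .
\end{equation}
Since $\int_0^\infty\vp^2\Gamma^{-2}dy\lesssim\phi^{-1}$ and $\phi^{-1}\le\vt$, we also have
\begin{equation}\label{e0}
\|dW\eta_0\|+\|\vp\la^{3/2}dW\eta_0\|+\|\vp\la^{-1/2}dW\p_x\eta_0\|\lesssim X_0 .
\end{equation}

By \eqref{wall} and Lemma \ref{transport},
\[
X_0\lesssim|W\tilde c|_0\le X_c .
\]
Lemma \ref{scalar}(iii), applied to $P_2b=\tilde c-q\eta_1$, and \eqref{e1} give
\[
X_b\lesssim K^{-1/6}\|\mu W(\tilde c-q\eta_1)\|\lesssim K^{-1/6}(X_c+X_b),
\]
so $X_b\lesssim X_c$. Next we apply Lemma \ref{scalar}(i) to \eqref{V}. The wall terms are bounded by $X_0$. The term $\eta R$ is bounded by \eqref{e1} and \eqref{e0}. The coefficient of $b$ is $\cO(1/\vp)$, and
\[
(\vp/\mu+\vt\la^{-1/2})\frac\la\vp\lesssim\la^{5/6}+\frac{\vt\la^{1/6}}{\vp^2}\le\la^{1/2}\mu^2+\frac{\vt\mu}{\vp^2}.
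\]
Therefore
\[
X_V\lesssim\|f\|_{\Y_{t'}}+X_0+X_b\lesssim\|f\|_{\Y_{t'}}+X_c .
\]

Finally we estimate $\la^{-1/2}W$ applied to \eqref{ct}. For the terms with a $z$-derivative we use $\kk\le\la^2$, which is the Gevrey-$2$ condition. It gives
\[
\vp\la^{-1/2}\kk\le\vp\la^{3/2}\lesssim\la\mu\lesssim\vp^{-1}\la^{1/2}\mu^2 .
\]
So $\vp\p_z\eta_0$, $\vp V_z$, $\vp^2b_z$ and $\vp\p_z\eta_1$ are controlled by \eqref{e0}, $X_V$, $X_b$ and \eqref{e1}, respectively. Since $\la^{-1/2}\lesssim\vt\mu/\vp$, the terms $\vp^2b_x$, $b_y$ and $b/\vp$ are controlled by $X_b$. Since $\vt\la\ge1$ and $\yy\lesssim\la^{1/2}$, the terms $\vp V_x$ and $\vp^2\yy V_y$ are controlled by $X_V$. The term $\vp\p_x\eta_0$ appears in \eqref{e0}, and the undifferentiated terms are bounded by $X_c$, $X_V$, \eqref{e1} and \eqref{e0}. Lemma \ref{scalar}(ii) now yields
\[
X_c\lesssim K^{-1/6}\big(\|f\|_{\Y_{t'}}+X_c+X_b+X_V+X_0\big)\lesssim K^{-1/6}\big(\|f\|_{\Y_{t'}}+X_c\big).
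\]
For large $K$, all four quantities are thus bounded by $C\|f\|_{\Y_{t'}}$. As $A=V+(\eta_0+\eta_1)U_y$ and $U_y=\cO(d)$, we obtain $\|WA\|\lesssim\|f\|_{\Y_{t'}}$. This is \eqref{low}. \qed

\section{Proofs of the main theorems}
\noindent{\bf Proof of Theorem \ref{main1}.}
\emph{Existence.} We solve \eqref{rem-eq} by Newton's method with a shrinking radius, as in \cite{Ni}. Fix $K$ and $\delta$ as in Proposition \ref{key}. Let $t_n=\rho_0(\frac34+2^{-n-2})$, $Z_0=0$ and $f_0=-R^s$, and define
\[
\cL_{U^s+Z_n}A_n=f_n,\qquad Z_{n+1}=Z_n+A_n,\qquad f_{n+1}=-Q(A_n,A_n).
\]
Then $\cL_{U^s}Z_n+Q(Z_n,Z_n)+R^s=-f_n$. Put $\epsilon_n=\|f_n\|_{\Y_{t_n}}$. As long as $\tn{Z_n}_{t_n}\le\delta$, the estimates \eqref{key-est}, \eqref{loss} and \eqref{Q} give
\[
\tn{A_n}_{t_{n+1}}\le C_1^{n+1}\epsilon_n,\qquad\epsilon_{n+1}\le C_1^{n+1}\epsilon_n^2,
\]
with $C_1\ge1$ independent of $L$. Hence $C_1^{n+2}\epsilon_n\le(C_1^2\epsilon_0)^{2^n}$. By Proposition \ref{app}, $\epsilon_0$ is finite and tends to $0$ with $L$. For small $L$ we therefore have $\sum\tn{A_n}_{t_{n+1}}\le\delta$, and the iteration never stops. The $Z_n$ converge to a solution $Z$ of \eqref{rem-eq} with $\tn Z_{t_*}\le\delta$, where $t_*=\frac34\rho_0$. The lower bound for $u$ is part of \eqref{bg}.

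\emph{Smoothness.} Let $Z^h=Z(x-h,\cdot)$ for $h>0$. The weights decrease in $x$, so $\tn{Z^h}_{t_*}\le\delta$. Subtracting the two equations, we see that
\[
\cL_{U^s+(Z+Z^h)/2}\frac{Z-Z^h}h
\]
is bounded in $\Y_{t_*}$ as $h\to0$. By Proposition \ref{key}, $Z_x\in\X_t$ for all $t<t_*$. The same argument for the differentiated equations gives $\p_x^jZ\in\X_t$ for all $j$. Equation \eqref{rem-eq} expresses $Z_{yy}$ through terms with fewer $y$-derivatives, so all $y$-derivatives follow by induction. Thus $Z\in\cD_{\rho_0/4}$.

\emph{Uniqueness.} Let $U'$ be another solution with $U'-U_e\in\cD$, equal to $U$ for $x\le x_0$, where $0\le x_0<L$. By Lemma \ref{quot}, $U'-U$ vanishes to infinite order at $x_0$. Take $x_0$ as the origin and $U$ as $U^s$, with a smaller $\rho_0$. On the wall, $Z=(U'-U)/2$ satisfies $Z=Z_{yy}=Z_{yyy}=0$. Its norm $\tn Z_{\rho_0}$ is as small as we like on a short interval, and $\cL_{U+Z}Z=0$. By Proposition \ref{key}, $Z=0$ on that interval. Hence $U'=U$ for all $x\le L$.

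\emph{Continuity.} The formal coefficients $U_j^n$ converge to $U_j$ in a fixed space $\cD_\rho$. In particular they are bounded, so the same cut-offs can be used in Borel's lemma for all $n$. Then $U^{s,n}-U^s\to0$ and $R^{s,n}\to R^s$ in $\cD_{4\rho_0}$, for a suitable $\rho_0$. The construction above works with the same $K,\delta,L$ for all large $n$, and
\[
\cL_{U^s+(Z+Z^n)/2}(Z^n-Z)=R^s-R^{s,n}+(\cL_{U^s}-\cL_{U^{s,n}})Z^n\to0\quad\text{in }\Y_{t_*}.
\]
So $Z^n\to Z$ in $\X_t$ for $t<t_*$. The bounds on higher derivatives are uniform in $n$, and interpolation gives convergence in $\cD_{\rho_0/4}$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main2}.}
Take $u=\vp$. Let $w$ be smooth, with $w=0$ on $[0,2]$, $w=(y-4)^2$ on $[3,6]$, $w\ge4$ on $[6,\infty)$, and $w$ constant on $[7,\infty)$. For large $k$ put $\nu=e^{i\pi/4}\sqrt k$ and $m=\nu+ikw$. If $\psi(y)$ vanishes for $y\le3$, then
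\[
\cL_U\big(e^{\nu x+ikz}(0,\psi')\big)=e^{\nu x+ikz}(0,T\psi),\qquad T\psi=m\psi'-m'\psi-\psi''' .
\]
Call a function \emph{negligible} if it and each of its derivatives are $O(e^{-c\sqrt k})$, for one fixed $c>0$. We construct $\psi$ such that $T\psi$ is negligible.

On $[3,6]$ let $\xi=\nu^{1/2}(y-4)$, so that $m=\nu(1+\xi^2)$. The entire function
\[
\Psi(\xi)=(1+\xi^2)\int_{-\infty}^\xi e^{-r^2/2}dr+\xi e^{-\xi^2/2}
\]
satisfies $\Psi'''=2e^{-\xi^2/2}=(1+\xi^2)\Psi'-2\xi\Psi$. So $\psi_0=\nu\Psi/\sqrt{2\pi}$ solves $T\psi_0=0$ on $[3,6]$. Since $\operatorname{Re}\xi^2=\sqrt{k/2}\,(y-4)^2$, the function $\psi_0$ is negligible on $[3,\frac72]$, and $\psi_0-m$ is negligible on $[5,6]$. On these intervals we join $\psi_0$ to $0$ and to $m$. The resulting function has an error which is negligible, apart from the term $Tm=-m'''$ on $[6,7]$.

To cancel this term, we solve
\[
m\omega-\omega''-m'\int_5^y\omega\,dy'=m'''\quad\text{for }y>5,\qquad\omega(5)=0 .
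\]
Let $\varkappa=\sqrt k/10$ and $q=e^{\varkappa|y-8|}$, and test with $e^{-i\pi/4}q^2\bar\omega$. We have $w\ge1$ for $y\ge5$. Also $m'=0$ for $y\ge7$, and $q$ decreases exponentially on $[5,7]$. So the real part of the form is at least
\[
2^{-1/2}\big(k\|q\omega\|^2+\|q\omega'\|^2\big)-2\varkappa\|q\omega\|\|q\omega'\|-Ck\varkappa^{-1}\|q\omega\|^2,
\]
which is coercive for large $k$. The Lax--Milgram theorem gives a solution with $\|q\omega\|+\|q\omega'\|\lesssim ke^{2\varkappa}$. By this bound and the equation, $\omega$ is negligible on $[5,\frac{11}2]$ and on $[11,12]$. We cut off $\omega$ in the second interval and its primitive in the first, and add the primitive to our function. We obtain $\psi$ with $T\psi$ negligible, $\psi'$ supported in $[3,12]$, and $\|\psi'\|_{L^2}\ge1$. The equation also gives $\|\psi'\|_{H^N}\le C_Nk^{N+1}\|\psi'\|_{L^2}$.

Now let $A=(1-\chi(kx))e^{\nu x+ikz}(0,\psi')$. If $L\le L_1:=c$, then $e^{\nu x}T\psi$ is bounded together with its $y$-derivatives. So the sum in \eqref{false} is at most $k^{C}e^{\rho k^{1/s}}\|\psi'\|_{L^2}$, while $\|A\|\gtrsim k^{-1}e^{L\sqrt{k/2}}\|\psi'\|_{L^2}$. As $s>2$, \eqref{false} fails for the real or the imaginary part of $A$ when $k$ is large. \qed

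\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
We prove Lemma \ref{solve}. The idea is to solve on short intervals in an analytic class, and to use \eqref{low} to show that analyticity is not lost. We use two kinds of weights, labelled by $\epsilon\in\{0,1\}$.
\begin{itemize}
\item For $\epsilon=0$, let $E=E_t$.
\item For $\epsilon=1$, let $\Pi=\Pi_n$, fix an allowed value $\sigma_*>0$, and put $\sigma_1=\sigma_*\rho_0/4$. With $\sigma=0$ in $E_t$, let
\[
E=E_t\exp\big((\sigma_1-K(x-x_0)_+)\kk\big).
\]
In this case the unknowns vanish for $x<x_0$ and are defined for $x<\min(L,x_0+\sigma_1/K)$.
\end{itemize}
The proofs of Lemma \ref{mult} and \eqref{Q} apply in both cases, with $\|\cE\|\lesssim K^{-1/2}\co q$. For $W=\La^iE$ with $0\le i\le13$, integrating $(yW^2)_y|H_k|^2$ by parts gives
\begin{equation}\label{gauss}
\|\yy WH\|\lesssim\|WH_y\|
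\end{equation}
for decaying $H$. In particular $\cT_U:\X^{12}_E\to\Y^{12}_E$ is bounded. In Steps 1 and 2 we take $U=\Pi U^s$.

\emph{Step 1: the lowest order.} By Lemma \ref{quot}, $\cL_UA=f$ is equivalent to
\[
\cM A:=A_x-(I+\cV)(A_{yy}/u)+\mathcal BA=(I+\cV)(f/u),
\]
where
\[
\mathcal BA=(I+\cV)\Big[u^{-1}\Big(wA_z+vA_y+A\cdot\nabla U-U_y\int_0^y\p_zA_2\,dy'\Big)\Big].
\]
The equation $\cS_UA=f$ has the same form with $\cV=0$ and is simpler, so we write out only the first case. Let $W=\La^iE$ with $i\le12$, and let $\mathbb H$ be the space of $F$ with $\|F\|_{0,W}<\infty$ and $F|_{y=0}=0$. By Hardy's inequality and \eqref{Us}, $\cV$ is bounded on $\mathbb H$. We claim that
\[
\cM_\nu=\nu\cM+(1-\nu)(\p_x-\vp^{-1}\p_y^2)+(1-\epsilon)K\kk,\qquad0\le\nu\le1,
\]
is an isomorphism from $\X^0_W$ onto $\mathbb H$, with inverse bounded by a constant $C(K)$.

Let $\cM_\nu A=F$, $h=WA_y$ and $m=h_y/\vp$. Then $m=0$ on the wall. Put $B=\|\La h\|+\|(\vp\La)^{1/2}m\|$. By \eqref{gauss}, $\|W\p_y\mathcal BA\|\lesssim B$. Since $|m|\le\sqrt y\|m_y\|_{L^2_y}$, we have for every $\iota>0$
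\begin{equation}\label{small}
\|m/\sqrt\vp\|+\Big\|\int_0^1|m|\frac{dy}y\Big\|_{L^2_{x,z}}\le\iota\|m_y\|+C_\iota B .
\end{equation}
Differentiate the equation in $y$ and apply $W$. We use $\p_y\cV F=U_yF_1/u+U_{yy}\int_0^yF_1/u$ and $u_y/u=g+\cO(1)$. With $a_\nu=1-\nu+\nu a$, we obtain
\begin{align*}
\p_xh_1+K\La h_1-a_\nu\p_ym_1-\nu agm_1&=G_1,\\
\p_xh_2+K\La h_2-a_\nu\p_ym_2&=G_2+G_3 .
\end{align*}
Here $G_3$ comes from $(w_y/u)am_1$, so $\|G_3\|\lesssim\|\p_ym_1\|$ by Hardy's inequality. By \eqref{beta}, \eqref{small} and Lemma \ref{mult},
\[
\|G_1\|+\|G_2\|\lesssim\|WF_y\|+C_\iota B+(\iota+K^{-1/2})\|m_y\| .
\]
We test the first equation with $-\p_ym_1$ and the second with a small multiple of $-\p_ym_2$. For $l=1,2$,
\begin{gather*}
-\langle\p_xh_l+K\La h_l,\p_ym_l\rangle\ge\tfrac K2\|(\vp\La)^{1/2}m_l\|^2-CK\|h_l\|^2,\\
\langle agm_1,\p_ym_1\rangle=-\tfrac12\int(ag)_ym_1^2\ge-C\|m_1/\sqrt\vp\|^2 .
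\end{gather*}
Testing instead with $\La h$ gives $K\|\La h\|\lesssim\|m_y\|+\|G_1\|+\|G_2\|$. We choose $\iota$ small and then $K$ large, and get
\[
\|m_y\|+K^{1/2}B\lesssim\|WF_y\| .
\]
With the equation and \eqref{gauss}, this gives $\|A\|_{\X^0_W}\lesssim_K\|F\|_{\mathbb H}$, uniformly in $\nu$.

By the method of continuity, it remains to see that $\cM_0$ has dense range. Let $F\in\mathbb H$ be smooth, supported in $\{x>0\}$ and in a bounded range of $y$, with finitely many modes. In each mode, $\cM_0A=F$ is solved by the semigroup of the self-adjoint Dirichlet operator $\vp^{-1}\p_y^2$ in $L^2(\vp\,dy)$. The solution is smooth in $x$ with values in $H^1_0$, hence so is $A_{yy}/\vp$. For large $y$ it solves a heat equation with constant coefficients and decays like $e^{-y^2/8L}$. So $A\in\X_W^0$, and the claim is proved.

\emph{Step 2: higher derivatives.} We apply Step 1 with $\nu=1$ to $\p_x^jA$ and the weight $\La^iE$, for $i+j\le12$. The commutators with $\p_x^j$ are controlled by the cases with smaller $j$. When $\epsilon=1$, backward difference quotients show that these derivatives exist.

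The $y$-derivatives come from the equation $\cT_UA=f$. It expresses $A_{yy}/\vp$ through $f/\vp$, $A$, $\nabla A$, $\yy A_y$ and $U_yv[A]/\vp$, with smooth bounded coefficients. Thus $13-i-j$ derivatives in $y$ of $\p_x^jA_{yy}/\vp$, with weight $\La^iE$, are controlled by $f$ and by the corresponding quantities with $i+j$ larger by one. Downward induction, starting from $i+j=12$, gives the following two statements.
\begin{itemize}
\item[(a)] If $\epsilon=1$, then $\cT_U:\X^{12}_E\to\Y^{12}_E$ is an isomorphism, with inverse bounded by $C(K)$.
\item[(b)] If $\epsilon=0$, then $\|A\|_{\X_t}\lesssim_K\|\cT_UA\|_{\Y_t}+\|A\|_{12,\La E_t}$ for $A\in\X_t$.
\end{itemize}
The norm of $\X_t$ controls $13$ derivatives in $(x,y)$ of both $A$ and $A_y$. Hence
\[
\|A\|_{12,\La E_t}\le\iota\|A\|_{\X_t}+C_\iota\|\La^{13}E_t(A,A_y)\|\le2\iota\|A\|_{\X_t}+C'_\iota\|\La^{26}E_tA\| .
\]
These are the usual interpolation inequalities, applied in each mode on small squares of sides proportional to $\La^{-1}$ and $\La^{-13}$, on which the weights vary by a bounded factor. So (b) becomes
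\begin{equation}\label{rec}
\|A\|_{\X_t}\lesssim_K\|\cT_UA\|_{\Y_t}+\|\La^{26}E_tA\| .
\end{equation}
By \eqref{Q} and its proof, $\cT_U-\cT_{\Pi U^s}$ has norm $O(\delta)$ from $\X^{12}_E$ to $\Y^{12}_E$ for every background $U$. For small $\delta$, therefore, (a) and \eqref{rec} hold for all backgrounds.

\emph{Step 3: the a priori estimate.} Let $A\in\X_{t''}$ for all $t''<t$. We combine \eqref{rec} at radius $t'$ with \eqref{low} at radius $(t+t')/2$. Since $\La^{26}\Gamma\lesssim\la^{53}$,
\begin{equation}\label{apr}
\|A\|_{\X_{t'}}\lesssim_K(t-t')^{-53}\|\cT_UA\|_{\Y_t},
\end{equation}
uniformly in $L,\sigma,M$ and $\Pi$. Used at smaller radii, this also proves uniqueness in $\X_{t'}$.

\emph{Step 4: existence.} Let first $\Pi=\Pi_n$ and $f=\Pi_nf$. Suppose that we have a solution $A$ for $x<\ell$ which lies in $\X_{t'}$ for all $t'<t$. This is trivially true for $\ell=0$. Apply \eqref{apr} on $(0,\ell)$ with $\sigma=\sigma_*$, and let $M\to\infty$. The right side stays bounded, since $f$ has finitely many modes. Hence $e^{\sigma_1\kk}A\in\X_{t'}$ for all $t'<t$, where $\sigma_1$ does not depend on $\ell$.

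Let $x_0=\max(0,\ell-\sigma_1/2K)$. If $\ell>0$, let $\psi(x)$ be a cut-off equal to $1$ for $x\le x_0$ and to $0$ near and beyond $\ell$; if $\ell=0$, let $\psi=0$. Then $f-\cT_U(\psi A)$ vanishes for $x<x_0$, and (a) applies to it at every radius $t'<t$. The solution given by (a) does not depend on $t'$, by uniqueness. Adding it to $\psi A$, we obtain a solution for $x<\min(L,\ell+\sigma_1/2K)$. After finitely many steps we reach $L$.

For $\Pi=I$ and general $f$, solve $\cT_{\Pi_nU}A_n=\Pi_nf$. By \eqref{apr} with $\sigma=0$, the $A_n$ are bounded in $\X_{t'}$. A weak limit solves $\cT_UA=f$ and satisfies \eqref{key-est}. \qed

\begin{thebibliography}{99}
\bibitem{DM} A.-L. Dalibard and N. Masmoudi, Separation for the stationary Prandtl equation, Publ. Math. IH\'ES 130 (2019).
\bibitem{DK1} F. De Anna and J. Kortum, Linear instability of the Prandtl equations via hypergeometric functions and the harmonic oscillator, arXiv:2503.02417.
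\bibitem{DK2} F. De Anna and J. Kortum, Hadamard ill-posedness of the linearised Prandtl equations in Gevrey spaces, arXiv:2606.13542.
\bibitem{DG} H. Dietert and D. G\'erard-Varet, Well-posedness of the Prandtl equations without any structural assumption, Ann. PDE 5 (2019).
\bibitem{GZ} C. Gao and L. Zhang, On the steady Prandtl boundary layer expansions, arXiv:2001.10700.
\bibitem{GD} D. G\'erard-Varet and E. Dormy, On the ill-posedness of the Prandtl equation, J. Amer. Math. Soc. 23 (2010).
\bibitem{GI1} Y. Guo and S. Iyer, Regularity and expansion for steady Prandtl equations, Comm. Math. Phys. 382 (2021).
\bibitem{GI2} Y. Guo and S. Iyer, Validity of steady Prandtl layer expansions, Comm. Pure Appl. Math. 76 (2023).
\bibitem{GLMZ} Y. Guo, H. Li, X. Ma and M. Zhang, Validity of three-dimensional axisymmetric steady Prandtl expansion, arXiv:2611.02492.
\bibitem{IM} S. Iyer and N. Masmoudi, Global-in-$x$ stability of steady Prandtl expansions for 2D Navier--Stokes flows, arXiv:2008.12347.
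\bibitem{LMY} W.-X. Li, N. Masmoudi and T. Yang, Well-posedness in Gevrey function space for 3D Prandtl equations without structural assumption, Comm. Pure Appl. Math. 75 (2022).
\bibitem{LWY} C.-J. Liu, Y.-G. Wang and T. Yang, On the ill-posedness of the Prandtl equations in three-dimensional space, Arch. Ration. Mech. Anal. 220 (2016).
\bibitem{Ni} L. Nirenberg, An abstract form of the nonlinear Cauchy--Kowalewski theorem, J. Differential Geom. 6 (1972).
\bibitem{OS} O. A. Oleinik and V. N. Samokhin, Mathematical Models in Boundary Layer Theory, Chapman \& Hall/CRC, 1999.
\bibitem{SWY} W. Shen, Y. Wang and T. Yang, Global stability of three dimensional steady Prandtl equation, arXiv:2506.04578.
\end{thebibliography}

\end{document}
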